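\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{GF(2)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ot}{\widetilde{O}}

\title{A Bloom Filter Replacement with Almost Logarithmic Redundancy, Hash Functions Included}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a static dictionary that returns the $k$-bit value of each of $n$ given keys and may answer arbitrarily on other keys. For a universe of polynomial size it occupies $nk+\log n\,(\log\log n)^{O(1)}$ bits. A query takes $O(k)$ worst-case time on a word RAM with a parity instruction, which is optimal for this space and $\Theta(\log n)$-bit words. The preprocessing takes expected polynomial time.

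The space bound counts everything that a query reads. We assume no random hash functions and no lookup tables. The best previous bound of this kind was $nk+n^{2/3}\log^{O(1)}n$. Our method repairs the rank of a binary matrix using very few random bits, and stores the resulting linear computation inside the data itself.

As applications we obtain a Bloom filter replacement, and explicit $(U,n)$-universal sets of size $2^n n^{(\log\log n)^{O(1)}}\log U$. The latter improves the bound $2^n n^{O(\log n)}\log U$ of Naor, Schulman and Srinivasan.
\end{abstract}

\section{Introduction}

A \emph{Bloom filter}~\cite{bloom} answers membership queries about a set without storing its elements, at the price of some false positives. Its smallest known replacements are built from \emph{retrieval dictionaries}. Such a dictionary returns the $k$-bit value of each of $n$ stored keys, and need not recognize the keys that are not stored. It must use $nk$ bits, and whatever it uses beyond that is its \emph{redundancy}.

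Porat~\cite{porat}, and independently Dietzfelbinger and Pagh~\cite{DP}, built such dictionaries by solving a linear system with one equation per key. For small $k$, Porat obtains redundancy $o(n)$, constant query time and linear preprocessing time. Ribbon retrieval~\cite{ribbon} is a practical descendant of this method. Dietzfelbinger and Walzer~\cite{DW} reached redundancy $O(\log n)$ with constant query time for $k=1$, given fully random hash functions. Hu, Kuszmaul, Liang, Yu, Zhang and Zhou~\cite{revisited} proved that query time $t$ with $w$-bit words forces redundancy $\lfloor n\,e^{-O(wt/k)}\rfloor$. They matched this bound up to an additive $O(\log^2 n)$, again given free randomness.

These small redundancies do not count the hash functions. When the hash functions must be stored, the additive term of~\cite{revisited} becomes $n^{2/3}\log^{O(1)}n$. We reduce it to almost logarithmic. We write $\Ot(\log n)$ for $\log n\,(\log\log n)^{O(1)}$.

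\begin{thm}\label{main}
Let $k\le n$. Any $n$ keys from a universe of size $U\le 2^w$, with $k$-bit values, can be stored in a retrieval dictionary of
\[
nk+\Ot(\log n)+O(\log\log U)
\]
bits. The query algorithm is deterministic, reads only these bits, and takes $O(k)$ time in the worst case. The preprocessing takes expected time polynomial in $n$ and $\log U$.
\end{thm}

Our machine has addition, subtraction, multiplication, division, Boolean operations, shifts, and the parity of a word. Parity is used once per output bit. Without it, one may pay a factor $O(\log\log n)$ in time, or add a fixed table of $n^\varepsilon$ bits.

For $w=\Theta(\log n)$, the lower bound of~\cite{revisited} shows that redundancy $n^{o(1)}$ requires time $\Omega(k)$. As for the space, already for $k=1$ the best upper bound we know of, even with unlimited time, is the nonconstructive redundancy $\log n+\log\log U+O(1)$. For $U\ge 2n$ the redundancy is at least $\log\log U-O(1)$ (see~\cite{KS,NSS}). In one respect our dictionary is weaker than Porat's: its preprocessing is not linear. The result is asymptotic, and its constants are not practical.

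\subsection{Applications}

\emph{The full trade-off:} Let $w=\Theta(\log n)$, $U=n^{O(1)}$ and $k\le w$. For every $t\ge1$ there is a dictionary with query time $O(t)$ and space
\[
nk+O\bigl(n\,2^{-\Omega(wt/k)}\bigr)+\Ot(\log n),
\]
hash functions included. For $t\ge k$ this is Theorem~\ref{main}. For $t<k$ we use the dictionary of~\cite{revisited} with space $nk+O(n2^{-\Omega(wt/k)})+O(n^{0.67})$. Its last term is absorbed, because $wt/k=O(\log n)$.

\emph{Bloom filter replacement:} In section~\ref{s:member} we obtain a filter with $nk+k\,\Ot(\log n)$ bits and false positive probability $2^{-k}(1+O(k/n))$. The explicit filter of~\cite{revisited} has an additive term $O(n^{0.67})$.

\emph{Universal sets:} A set of binary strings of length $U$ is $(U,n)$-\emph{universal} if it shows all $2^n$ patterns on every $n$ positions. Naor, Schulman and Srinivasan~\cite{NSS} constructed one of size $2^nn^{O(\log n)}\log U$, and we know of no later improvement of the factor $n^{O(\log n)}$. Take our dictionary with $k=1$ and $U=n^2$. Run its query algorithm on every memory string of the stated length, answering $0$ if it exceeds its time or space bound. The resulting truth tables form an $(n^2,n)$-universal set. In~\cite{NSS} there is also an explicit family of $n^{O(1)}\log U$ maps from $U$ points to $n^2$ points, one of which is injective on any given $n$ points. Composing the two gives, deterministically, a $(U,n)$-universal set of size $2^{n+\Ot(\log n)}\log U$.

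\section{Outline}

Simple hashing into small buckets gives independent equations, provided that we allow slightly too many variables. We remove the surplus by making some of the variables linear functions of a smaller set. These functions need a short description, and a query must be able to read their values in constant time.

Section~\ref{s:host} shows how to store all the steps of a linear computation inside other data, at no cost in space. Section~\ref{s:fold} constructs linear maps with short descriptions that nearly preserve rank. Section~\ref{s:repair} combines them into a matrix, described by $\Ot(\log n)$ bits, that repairs the rank of any given system. Section~\ref{s:hash} builds the hash functions and the buckets. Section~\ref{s:dict} proves Theorem~\ref{main}, and section~\ref{s:member} treats membership queries.

\section{Storing Programs Inside the Data}\label{s:host}

Logarithms are binary, $[m]=\{0,\ldots,m-1\}$, and linear means linear over $\F$ unless another field is named. We fix an integer $\ell$, larger than a sufficiently large constant. Later $\ell$ will be the logarithm of the number of keys being handled. Put $\lambda=\lceil\log\ell\rceil$, and let $\omega$ be the power of two in $[32\ell,64\ell)$. A \emph{cell} is a string of $\omega$ bits, which we also view as an element of $K=GF(2^\omega)$. Arithmetic on $O(1)$ cells takes constant time.

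\begin{definition}
A \emph{program} with input $y$ is an array of cells defined by rules $c_i=L_i(y,c)$. Each $L_i$ is linear and uses only cells that precede $c_i$ in some fixed order. Given $i$ and a bit string called the \emph{description}, one can evaluate $L_i$ in constant time, and one can locate the $i$-th output cell in constant time. The \emph{size} of the program is the number of bits in its cells.
\end{definition}

The next statement abstracts the sparsification trick of Hu, Liang, Yu, Zhang and Zhou~\cite{dictionary}; see also the augmented retrieval of~\cite{revisited}. Given an arbitrary array $a$ of the same size as a program, we \emph{host} the program in $a$ by overwriting $a$ with
\[
\hat c_i=a_i+L_i(y,\hat c).
\]

\begin{thm}\label{host}
Any $a_i$ can be recovered in constant time from $\hat c$, $y$ and the description. Moreover $\hat c=c+Ca$, where the matrix $C$ depends only on the rules.
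\end{thm}
\begin{proof}
We have $a_i=\hat c_i+L_i(y,\hat c)$. By induction along the order, $\hat c$ is a linear function of $(y,a)$. It equals $c$ when $a=0$.
\end{proof}

Thus $a$ stays readable, and so are the outputs of the program, up to an offset that is known during preprocessing.

\begin{thm}\label{mult}
Multiplication of a cell by a fixed $\alpha\in K$, and the transpose of this map, have programs of $O(\lambda^2)$ cells. If $\alpha$ is a polynomial of degree less than $e$, the description has $O(e)$ bits, apart from $O(\ell)$ bits that do not depend on $\alpha$.
\end{thm}
\begin{proof}
Write $K=\F[x]/(P)$ and let $\tilde\alpha$ be the quotient of $\alpha x^\omega$ by $P$. For a cell $s$, the quotient of $\alpha s$ by $P$ equals the quotient of $\tilde\alpha s$ by $x^\omega$ (Barrett reduction). So our map is $T_1+T_2T_3$, where each $T_i$ takes $\omega$ consecutive coefficients of the product with a stored polynomial, namely $\alpha$, $P$ or $\tilde\alpha$. The transpose of such a map has the same form, with the polynomial reversed.

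To multiply by a stored polynomial we use a folklore trick. Let $f=\lceil\log(\omega+1)\rceil$, and split both factors into $f$ pieces according to the exponents modulo $f$. In the integer product of two pieces, each coefficient is at most $\omega<2^f$, and the coefficients are $f$ positions apart. Masking this integer therefore gives the product over $\F$. We add the $f^2$ products using a running sum.
\end{proof}

\section{Folding}\label{s:fold}

Let $F$ be a field of characteristic two. Consider vectors $z=(z_{s,v})$ with $R$ \emph{blocks} $s\in[R]$ and $m$ positions $v\in[m]$, where $m$ is a power of two and $16m\le 2^{2\ell}$. Entries outside this range are zero. The \emph{fold} with multiplier $\alpha\in F$ and shifts $\rho_s\in[16m]$ maps $z$ to the vector in $F^{17m}$ with entries
\[
\sum_{s}\alpha^s z_{s,\,i-\rho_s},\qquad i\in[17m].
\]
Put $\pi(s,v)=v+\rho_s$.

Scaling by powers of $\alpha$ comes from the rank extractors of Gabizon and Raz~\cite{GR}, and shifting comes from the dimension expanders of Dvir and Shpilka~\cite{DS}. Lossy rank condensers were introduced in~\cite{FG}, and~\cite{GRSZ,CDG} give constructions over small fields. We need particular seed lengths and small programs, so we prove what we use. Our shifts follow Ajtai, Iwaniec, Koml\'os, Pintz and Szemer\'edi~\cite{AIKPS}.

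\begin{thm}\label{shifts}
Let $\lambda\le e=O(\ell)$ and $R\le2^e$. There are random shifts, each computable in constant time from an $O(e)$-bit description, such that every $S\subseteq[R]\times[m]$ satisfies
\[
\E|\pi(S)|\ \ge\ \frac{|S|}{1+R2^{-e}+|S|/(16m)}.
\]
The distribution of the description does not depend on $m$.
\end{thm}
\begin{proof}
Put $q=16m$. Choose a uniformly random prime $p\in[2^{4e},2^{4e+1}]$, and fix a prime $p'\in[2^{6e},2^{6e+1}]$. Let $r_s=(as+a')\bmod p'$ for uniform $a,a'\in[p']$, and let $\rho_s=r_sp^{-1}\bmod q$. We also store the $u<p$ for which $p$ divides $1+u2^{2\ell}$. One division then gives $p^{-1}$ modulo $2^{2\ell}$, and hence modulo $q$.

Let $\zeta=\exp(2\pi\sqrt{-1}/q)$ and $0<|j|\le q/2$. Fix $p$, and take $\tau\equiv jp^{-1}\pmod q$ with $0<|\tau|\le q/2$. Summing a geometric series gives $|\E\zeta^{j\rho_s}|\le q/(2p'|\tau|)$. This is at most $2^{1-2e}$ unless $|\tau|<q2^{-4e-2}$. In that case $|p\tau|<q/2$, so $p\tau=j$ and $p$ divides $j$. At most $2\ell\le2^{e+1}$ primes divide $j$, and there are at least $2^{3e}$ choices of $p$. Given $p$, the shifts are pairwise independent, so
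\[
|\E\zeta^{j(\rho_s-\rho_{s'})}|\le2^{2-4e}+2^{1-2e}\le2^{-e}\qquad(s\ne s').
\]

Let $n_s$ be the number of elements of $S$ in block $s$. By Fourier expansion modulo $q$, Cauchy--Schwarz and Parseval, blocks $s\ne s'$ contain in expectation at most $n_sn_{s'}/q+2^{-e}\sqrt{n_sn_{s'}}$ pairs with equal $\pi$. There are no such pairs inside a block. So the number $X$ of ordered pairs of distinct elements of $S$ with equal $\pi$ has $\E X\le|S|^2/q+R2^{-e}|S|$. Finally $|\pi(S)|\ge|S|^2/(|S|+X)$ by Cauchy--Schwarz, and we apply Jensen's inequality.
\end{proof}

Order the coordinates $(s,v)$ lexicographically. A subspace of dimension $d$ has a basis $(z^\kappa)$, indexed by $d$ coordinates called \emph{pivots}, in which the first nonzero entry of $z^\kappa$ is at $\kappa$. Let $W(Y)$ be the matrix with a column for each pivot, a row for each $(i,j)\in[17m]\times[J]$, and entries
\[
W(Y)_{(i,j),\kappa}=\sum_sY^{2^js}z^\kappa_{s,\,i-\rho_s}.
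\]

\begin{thm}\label{det}
Fix the shifts. Let $S_0,\ldots,S_{J-1}$ be sets of pivots such that, for $j<j'$, every block meeting $S_j$ comes after every block meeting $S_{j'}$. If $\alpha$ is uniform in a finite set $\Gamma\subseteq F$, then
\[
\E\rank W(\alpha)\ge\bigl(1-R2^J/|\Gamma|\bigr)\sum_j|\pi(S_j)|.
\]
\end{thm}
\begin{proof}
Choose $S'_j\subseteq S_j$ that $\pi$ maps bijectively onto $\pi(S_j)$. Consider the square submatrix with columns $\kappa\in S_j'$ and rows $(\pi(\kappa),j)$, for all $j$. Write $s(\kappa)$ for the block of $\kappa$. The entry in row $(i,j)$ and column $\kappa$ is divisible by $Y^{2^js(\kappa)}$. So a term of the determinant that matches each $\kappa$ to a row with second index $j(\kappa)$ is divisible by $Y$ to the power $\sum_\kappa2^{j(\kappa)}s(\kappa)$.

By the rearrangement inequality, this exponent is smallest exactly when $j(\kappa)=j$ for all $\kappa\in S'_j$. The coefficient of the smallest power is therefore
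\[
\prod_j\det\bigl(z^\kappa_{s(\kappa),\,i-\rho_{s(\kappa)}}\bigr)_{i\in\pi(S_j),\ \kappa\in S'_j}.
\]
The displayed entry is zero for $i<\pi(\kappa)$ and nonzero for $i=\pi(\kappa)$. Each factor is thus triangular with nonzero diagonal, and the determinant is a nonzero polynomial. Its degree is at most $R2^J\sum_j|\pi(S_j)|$. The corank of the submatrix at $\alpha$ is at most the multiplicity of $\alpha$ as a root, and the multiplicities sum to at most the degree.
\end{proof}

We derive two kinds of maps. The first is almost injective on a small subspace, and the second is almost surjective on a large one.

\begin{thm}[Condenser]\label{cond}
Let $d,t,N$ be powers of two with $\ell^7d\le t\le N\le2^{\ell+1}$. There is a random linear map $\Phi:\F^N\to\F^t$ such that every subspace $V$ of dimension at most $d$ satisfies
\[
\dim(V\cap\ker\Phi)\le(\ell^7d/t)\dim V
\]
with probability at least $1-\ell^{-4}$. Both $\Phi$ and $\Phi^\T$ have programs of size $O(\lambda^2N)$ with descriptions of $O(\lambda+\log(N/d))$ bits.
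\end{thm}
\begin{proof}
View the input as a vector over $K$, with $m=t/(32\omega)$ and $R=32N/t$. Put $e=\lambda+\log(32N/d)$, so that $R2^{-e}\le d/t$. Fold with the shifts of Theorem~\ref{shifts} and with a uniformly random polynomial $\alpha$ of degree less than $e$. Pad the output with zeros.

The $K$-span of $V$ has dimension $d'\le\dim V$ over $K$. Apply Theorem~\ref{det} with $J=1$ and all of its pivots. On this span, the kernel has expected $K$-dimension at most
\[
d'\bigl(3R2^{-e}+d'/(16m)\bigr)\le3\omega d'd/t.
\]
Multiply by $\omega$ to pass to $\F$, and use Markov's inequality with $3\omega^2\ell^4\le\ell^7$.

The program is Horner's rule: $y_{R,i}=0$ and $y_{s,i}=\alpha y_{s+1,i}+z_{s,i-\rho_s}$, with output $y_0$. The transposed program starts from its input $y'_0$, and obtains $y'_{s+1,i}$ from $y'_{s,i}$ by the transposed multiplication. Its output entry $(s,v)$ is $y'_{s,v+\rho_s}$. Each program makes $17N/\omega$ multiplications, to which we apply Theorem~\ref{mult}.
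\end{proof}

\begin{thm}[Extractor]\label{ext}
Let $d,N$ be powers of two with $\lambda^3\le d\le N\le\min(\ell^{30}d,2^{\ell+1})$, and put $t=17d/256$. There is a random linear map $\Phi:\F^N\to\F^t$ such that every subspace $V$ of dimension at least $2t$ satisfies $\dim\Phi(V)\ge3t/4$ with probability at least $1-\ell^{-4}$. Both $\Phi$ and $\Phi^\T$ have programs with descriptions of $O(\lambda^3)$ bits. Their size is $O(\lambda^3N)$ if $d\ge\ell^2$, and $O(\omega\lambda^3N)$ in general.
\end{thm}
\begin{proof}
Let $c$ be the power of two in $[2^{10}\lambda,2^{11}\lambda)$. Put $F=GF(2^c)$, $m=d/(256c^2)$ and $R=N/m\le\ell^{31}$. Regard each input bit as an element of $F$. Fold with a uniform $\alpha\in F$ and with the shifts of Theorem~\ref{shifts} for $e=c$. One fold outputs $17mc$ bits, and $\Phi$ is the concatenation of $c$ independent folds.

Consider one fold and a binary subspace of dimension at least $1025mc$. Scan the blocks from last to first, closing a set as soon as it contains at least $1024m$ pivots. Each set has fewer than $1025m$ pivots, so we obtain $J=31c/32$ sets $S_j$. By Theorem~\ref{shifts}, $\E|\pi(S_j)|\ge\frac{32}{33}\cdot16m$.

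The basis vectors are binary. Hence row $(i,j)$ of $W(\alpha)$ consists of the $2^j$-th powers of the $i$-th entries of their folds. A dependence over $\F$ among these folds is therefore a dependence among the columns of $W(\alpha)$. Since $R2^{J-c}\le1/100$, Theorem~\ref{det} shows that the expected rank of the fold over $\F$ is at least
\[
\tfrac{99}{100}\cdot\tfrac{31}{32}\cdot\tfrac{32}{33}\cdot16mc\ \ge\ \tfrac78\cdot17mc.
\]
Apply this to each fold, on the common kernel in $V$ of the previous folds. That kernel has dimension at least $t\ge1025mc$, and the ranks obtained add up to $\dim\Phi(V)$. By the Azuma--Hoeffding inequality their sum is below $3t/4$ with probability at most $\exp(-c/32)\le\ell^{-4}$.

The programs are the same recurrences as before. We store a vector in $F^{17m}$ as $c$ arrays of $17m$ bits, and we put the $c\times c$ binary matrix of $\alpha$ in the description. A step of the recurrence is then $O(c^2)$ additions of arrays. If $d\ge\ell^2$, then $\omega$ divides $m$ and the arrays consist of whole cells. Otherwise we pad the arrays to whole cells and assemble the output by running sums, which costs a further factor $O(\omega)$.
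\end{proof}

\section{Repairing the Rank of a Matrix}\label{s:repair}

Suppose that we may change a matrix $M$ only by adding $A^\T HB$, where $A$ and $B$ are given matrices with $N$ rows each. Define the \emph{deficiency} of $(M,A,B)$ as
\[
\delta=\min\{\dim A(\ker M^\T),\ \dim B(\ker M)\}\le N.
\]
Then
\begin{equation}\label{inv}
\rank M+\delta=\min\Bigl\{\rank\begin{pmatrix}M&A^\T\end{pmatrix},\ \rank\begin{pmatrix}M\\B\end{pmatrix}\Bigr\},
\end{equation}
and the right side does not change when we add $A^\T HB$ to $M$.

\begin{definition}
A random $N\times N$ matrix $H$ is a \emph{$(d,d')$-repair of order $N$ with error $\eta$} if, for every $(M,A,B)$ of deficiency at most $d$, the deficiency of $(M+A^\T HB,A,B)$ is at most $d'$ with probability at least $1-\eta$.
\end{definition}

The sum of a $(d,d')$-repair and an independent $(d',d'')$-repair is a $(d,d'')$-repair, and the errors add.

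\begin{thm}\label{halve}
Let $d,N$ be as in Theorem~\ref{ext}. The sum of $16$ matrices $\Phi^\T\Psi$, formed from $32$ independent extractors, is a $(d,d/2)$-repair with error $32\ell^{-4}$.
\end{thm}
\begin{proof}
Add the matrices one at a time, and let $M$ be the current matrix. Suppose that $\delta\ge d/4\ge2t$. Except with probability $2\ell^{-4}$, the map $\Phi A$ has rank at least $3t/4$ on $\ker M^\T$, and so does $\Psi B$ on $\ker M$. Then
\[
t+\rank(M+A^\T\Phi^\T\Psi B)=\rank\begin{pmatrix}M&(\Phi A)^\T\\ \Psi B&I\end{pmatrix}\ge\rank M+\frac{3t}4+\frac{3t}4.
\]
To see the inequality, change bases so that $M$ is an identity matrix padded with zeros, and eliminate with this identity. What remains has a zero corner, and its two off-diagonal blocks have rank at least $3t/4$ each. So $\delta$ drops by at least $t/2>d/32$.

If instead $\delta<d/4$, the new deficiency is less than $d/4+t\le d/2$. Thus $16$ steps bring the deficiency to at most $d/2$, and no step takes it back above $d/2$.
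\end{proof}

We call this repair a \emph{halving}. Its description is short only when $N/d$ is small, so we condense first.

\begin{thm}\label{wrap}
Let $\Phi,\Psi$ be independent condensers with parameters $d,t,N$, and let $H$ be an independent $(d,d')$-repair of order $t$ with error $\eta$. Then $\Phi^\T H\Psi$ is a $(d,\,d'+\ell^7d^2/t)$-repair of order $N$ with error $\eta+2\ell^{-4}$.
\end{thm}
\begin{proof}
Let $(M,A,B)$ have deficiency $\delta\le d$. Apply Theorem~\ref{cond} to $\delta$-dimensional subspaces of $A(\ker M^\T)$ and of $B(\ker M)$. The deficiency $\delta'$ of $(M,\Phi A,\Psi B)$ then lies between $\delta-\ell^7d^2/t$ and $\delta$. By~\eqref{inv}, $H$ changes the rank by at least $\delta'-d'$. By~\eqref{inv} again, the new deficiency with respect to $A,B$ is at most $\delta-\delta'+d'$.
\end{proof}

\begin{thm}\label{repair}
Let $N\in[2^{\ell/2},2^{\ell+1}]$ be a power of two.
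\begin{enumerate}
\item For every integer $g\ge20\lambda$ with $2^{-g}N\ge\ell^5$ there is an $(N,2^{-g}N)$-repair of order $N$. The distribution of its description depends on $\ell$ and $g$, but not on $N$.
\item There is an $(N,\lambda^3)$-repair of order $N$.
\end{enumerate}
Both have error $O(\ell^{-3})$, and programs of size $O(\lambda^4N)$ with descriptions of $O(\ell\lambda^3)$ bits.
\end{thm}
\begin{proof}
\emph{A recursion.} Put $\Lambda=2^{7\lambda}\ge\ell^7$. We define two families of $(d,2^{-\gamma}d)$-repairs of order $N'$. Here $d\le N'\le N$ are powers of two. The repair $H(N',d,\gamma)$ is defined for $\gamma\ge3$ and $N'\le\Lambda2^\gamma d$. The repair $S(N',d,\gamma)$ is defined for $\gamma\ge2$ and any such $N'$. With $t=\Lambda2^{\gamma+1}d$, let
\[
S(N',d,\gamma)=\begin{cases}H(N',d,\gamma+1)&\text{if }N'\le t,\\ \Phi^\T H(t,d,\gamma+1)\Psi&\text{otherwise.}\end{cases}
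\]
In the second case Theorem~\ref{wrap} applies, and $\ell^7d^2/t\le2^{-\gamma-1}d$. Let $H(N',d,3)$ be a sum of three halvings. For $\gamma\ge4$, put $\gamma_1=\lfloor\gamma/2\rfloor$ and $\gamma_2=\lceil\gamma/2\rceil$, and let
\[
H(N',d,\gamma)=S(N',d,\gamma_1)+S(N',2^{-\gamma_1}d,\gamma_2).
\]
All random choices are independent.

The quantity $\gamma-2$ is split as evenly as possible between the two recursive calls of $H$. So the recursion tree has $\gamma-2$ leaves and depth $\lceil\log(\gamma-2)\rceil$. The target $2^{-\gamma}d$ decreases by at most a factor two per level. If it is at least $\ell^4$ at the root, then all halvings have $d\ge\ell^2$.

The halvings have descriptions of $O(\gamma\lambda^3)$ bits in total. The condensers of a node with parameter $\gamma'$ have $N'/d\le\Lambda2^{2\gamma'}$, so they take $O(\lambda+\gamma')$ bits. The values $\gamma'$ on one level of the tree sum to $O(\gamma)$, so all the condensers take $O(\gamma\lambda)$ bits.

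\emph{Part 1.} Start with $20\lambda$ halvings of order $N$. Then, while the current bound is $2^{-e}N$ with $e<g$, add $S(N,2^{-e}N,\gamma)$ with $\gamma=\max(2,\min(\lceil e/2\rceil,g-e))$. There are $O(\lambda)$ such rounds, and their values of $\gamma$ sum to $O(\ell)$. In each round $t\le2^{7\lambda+2-e/2}N\le N/\ell^2$, and the target of the call to $H$ is at least $\ell^4$. Altogether we use $O(\ell)$ condensers and extractors. This gives the error and the length of the description.

The program consists of components, each of which is one of these maps, a transpose, or a sum of two arrays. There are $O(\lambda)$ components of order $N$, and we give each a slot of size $O(\lambda^3N)$. The other $O(\ell)$ components have order at most $N/\ell^2$, and we give each a slot of size $O(\lambda^3N/\ell^2)$. The total size is $O(\lambda^4N)$.

For each component, a directory entry of $O(\lambda)$ bits records its type, the slots it reads, the position of its description, and the logarithms of the ratios between $N$ and its parameters. The rule of a cell is thus found in constant time. The directory and the random choices depend only on these ratios, and not on $N$.

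\emph{Part 2.} Use part 1 with $d=2^{-g}N\in[\ell^5,2\ell^5)$. Then use Theorem~\ref{wrap}, with $t$ the least power of two above $\ell^7d^2$. The loss is less than one, hence zero. Since $t\le\ell^{18}$, we may take for the inner repair $O(\lambda)$ halvings that bring $d$ below $\lambda^3$. Their total size is $\ell^{O(1)}$.
\end{proof}

\section{Using Simple Hash Functions}\label{s:hash}

A random bit string is \emph{$\varepsilon$-biased} if $|\E(-1)^{f}|\le\varepsilon$ for every nonzero linear function $f$ of it. Every affine subspace then has probability within $\varepsilon$ of its probability under the uniform distribution, since its indicator is an average of signed characters. From now on $\varepsilon=2^{-\ell\lambda^{16}}$.

We host the powering generator of~\cite{AGHP}. The offset that hosting introduces does not affect its bias.

\begin{thm}\label{table}
Let $L\le2^\ell$. In any fixed array of $O(\lambda^{18}L)$ cells we can host a program whose stored output is an $\varepsilon$-biased table of $L$ cells. Its input and description take $O(\ell\lambda^{16})$ bits.
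\end{thm}
\begin{proof}
Choose $\lambda^{16}$ independent uniform pairs $\alpha_j,\beta_j\in K$. The $\beta_j$ are the input. The program computes $\beta_j\alpha_j^i$ for $i\in[L]$ by repeated multiplication, and outputs the cells $\sum_j\beta_j\alpha_j^i$. By Theorem~\ref{host}, hosting adds an offset that does not depend on the $\beta_j$.

A nonzero linear function of the table has the form $z\mapsto\operatorname{Tr}\sum_i\theta_iz_i$ with $\theta\ne0$. Given the $\alpha_j$, its value is uniform unless every $\alpha_j$ is a root of $\sum_i\theta_iY^i$. That event has probability at most $(L/2^\omega)^{\lambda^{16}}\le\varepsilon$.
\end{proof}

Let $\nu\le n$ and $\ell=\lceil\log\nu\rceil$, and let the universe have size $n^{O(1)}$. Let $D$ be the power of two in $[\lambda^5,2\lambda^5)$, and put
\[
b=D^3,\qquad n_0=(1-2/D)b\omega,\qquad a_0=\lceil\ell/10\rceil,\qquad\mu=2^{a_0}n_0.
\]
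We hash $Q\mu\le\nu$ keys into $Q$ \emph{chunks}, and split each chunk into $2^{a_0}$ \emph{buckets}. A bucket has $b$ cells of variables $z_0,\ldots,z_{b-1}$. The last $24b/D$ of them are \emph{window cells}, and the others are \emph{main cells}. As in~\cite{DW}, a key is given two indices $i,i'\in[b]$ and two masks $u,u'\in\F^\omega$, and its equation is
\begin{equation}\label{row}
\langle u,z_i\rangle+\langle u',z_{i'}\rangle=\text{the value of the key}.
\end{equation}

\begin{thm}\label{buckets}
Using any fixed array of $\nu^{0.9}$ bits as a host, and $O(\ell\lambda^{17}+\log n)$ further bits, we can compute the chunk, bucket, indices and masks of a key in constant time. With probability $1-o(1)$:
\begin{enumerate}
\item Every chunk has $\mu\pm\mu^{3/4}$ keys.
\item In every bucket, the rows of the system~\eqref{row} are independent.
\item In every bucket, the columns that belong to main cells are independent.
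\end{enumerate}
\end{thm}
\begin{proof}
We use the standard moment bound (see~\cite{BR}). If $X$ is a sum of $t$-wise independent indicators and $t\le\E X$ is even, then $\E(X-\E X)^t\le(C_0t\,\E X)^{t/2}$ for an absolute constant $C_0$.

\emph{Chunks.} The chunks share their tables, as in the splitting trick of~\cite{DR}. Take a prime that exceeds $n^3$ and the size of the universe. The chunk of a key is given by a random polynomial of degree at most $43$ modulo this prime, reduced modulo $Q$. The moment bound with $t=44$ shows that a given chunk violates item 1 with probability $O(\mu^{-11})=O(\nu^{-1.1})$.

Two random polynomials of degree at most one similarly give $h_1,h_2$ with range $[L]$, where $L=\lceil\nu^{0.8}\rceil$. A table $T$ with $2L$ entries gives the key $x$ the hash value $T[h_1(x)]+T[L+h_2(x)]$. The probability that $x$ shares both of its entries with other keys of its chunk is $O((\mu/L)^2)=o(1/\nu)$. So we may assume that every key has an entry of its own within its chunk. Then a nonzero linear function of the hash values of a chunk is a nonzero linear function of $T$. These values are therefore $\varepsilon$-biased whenever $T$ is.

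\emph{Buckets.} We split gradually, following~\cite{CRSW}. Put $a_{j+1}=\lfloor a_j/2\rfloor$, stopping at $0$. The bucket number consists of $O(\lambda)$ fields, of $a_j-a_{j+1}$ bits each. Every field comes from its own independent table of Theorem~\ref{table}. The program masks and shifts these tables into a single one, so that a query reads only two entries. Hosting this last step just adds fixed bits to the fields.

Consider the $s$ keys of a chunk that have given values in the fields before field $j$, and suppose that $s$ is within a factor two of $2^{a_j}n_0$. Let $X$ count those with a given value in field $j$. Put
\[
\bar X=s2^{a_{j+1}-a_j},\qquad\eta=\frac1{\lambda^2D},\qquad t=2\Bigl\lceil\frac{2\ell}{a_{j+1}+1}\Bigr\rceil.
\]
Expanding the product shows that $\E(X-\bar X)^t$ differs from its value under full independence by at most $(2s)^t\varepsilon=2^{O(\ell\lambda)}\varepsilon$. Also $\eta^2\bar X\ge2^{a_{j+1}}\lambda\ell$. Hence
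\[
\Pr[|X-\bar X|>\eta\bar X]\le\Bigl(\frac{C_0t}{\eta^2\bar X}\Bigr)^{t/2}+2^{O(\ell\lambda)}\varepsilon=O(\nu^{-2}).
\]
A union bound over at most $\nu$ such groups shows that every bucket receives $n_0(1\pm1/D)$ keys. If a bucket has $r$ keys, then $\sigma=b\omega-r$ lies in $[b\omega/D,\,3b\omega/D]$.

\emph{Equations.} The indices and masks come from one more independent table. Suppose first that they are fully random. Let $z$ be nonzero in exactly $j=xb$ cells, and put $j'=\min(j,b-j)$. One row is orthogonal to $z$ with probability $\psi(x)=(1+(1-x)^2)/2$. The function $-\log\psi(x)-x$ is concave on $[0,1]$, vanishes at both ends, and exceeds $1/6$ at $x=1/2$. It is therefore at least $\min(x,1-x)/3$. Since $r\ge3b\omega/4$, the expected number of kernel vectors with exactly $j$ nonzero cells is at most
\begin{equation}\label{first}
b^{j'}2^{j\omega}\psi(x)^r\le b^{j'}2^{\sigma j/b-\omega j'/4}.
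\end{equation}
The event that a fixed $z$ is in the kernel is a disjoint union of $b^{2r}$ affine subspaces, one for each choice of the indices. So passing to our $\varepsilon$-biased rows changes any such expected count by at most $2^{b\omega}b^{2r}\varepsilon\le2^{-\omega}$.

Summing~\eqref{first}, the expected size of the kernel is at most $2+2^\sigma(1+b^22^{-\omega/4})$. The kernel always has at least $2^\sigma$ elements, and it has at least $2^{\sigma+1}$ if the rows are dependent. So item 2 fails with probability at most $2^{1-\sigma}+b^22^{-\omega/4}$.

A nonzero vector supported on main cells has $j'\ge24j/D$, so $\sigma j/b\le\omega j'/8$. By~\eqref{first}, item 3 fails with probability at most $b^22^{-\omega/8}+2^{-\omega}$. Both bounds are $O(\nu^{-3})$, and there are at most $\nu$ buckets.
\end{proof}

\section{Improved Dictionary}\label{s:dict}

We now prove Theorem~\ref{main}. Reduction modulo a prime, followed by a universal hash function, maps the keys injectively into $[n^2]$. This takes constant time and $O(\log n+\log\log U)$ bits~\cite{FKS}. We then treat each pair of a key and a bit position as a key with a one-bit value. So we may assume that $k=1$ and $U=n^{O(1)}$, and we must achieve constant query time.

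\subsection{Levels and parts}

Sort the keys and start with $\nu=n$. With the parameters of section~\ref{s:hash}, put $Q=\lfloor(\nu-\nu^{0.999})/\mu\rfloor$. The largest $Q\mu$ of the $\nu$ keys form a \emph{level}, and we continue with the remaining $\nu'\in[\nu^{0.999},2\nu^{0.999}]$ keys. When $\nu$ drops below a large constant, the remaining keys become \emph{exceptions}, which are stored explicitly with their values. There are $O(\log\log n)$ levels, and we build them from the smallest to the largest.

Each level is given a \emph{spare array} of $\nu^{0.995}$ bits. This is a piece of the previous level whose contents are already fixed, which hosts no program, and which is not an input of any program. For the smallest level we allocate a zero array of constant size. The tables of Theorem~\ref{buckets} are hosted in the spare array. We assume below that the three conclusions of that theorem hold.

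Let $Q_0$ be the power of two with $\nu^{0.99}\le Q_0\mu<2\nu^{0.99}$. \emph{Part} $0$ consists of the chunks in $[0,Q_0)$, and part $i\ge1$ of the chunks in $[2^{i-1}Q_0,2^iQ_0)$. The last part is cut off at $Q$. There are $O(\ell)$ parts. Let $N_i$ be $32b\omega/D$ times the number of buckets that part $i$ has before any cutting. This is a power of two in $[2^{\ell/2},2^\ell]$.

The unknowns of part $i$ are its main cells $Z_i$, and an array $Y_i$ with $22b/D$ cells for each of its buckets. This makes $n_0$ bits per bucket, so the level has exactly $Q\mu$ unknowns. The window cells are not unknowns. They will be the first cells of an $N_i$-bit vector $w_i$ that a hosted program outputs. The left sides of the equations of part $i$ are
\[
G_iZ_i+G'_iw_i .
\]
By Theorem~\ref{buckets}, $G_i$ has independent columns and $(G_i\ \ G_i')$ has independent rows. Let $I_i$ be the map that pads $Y_i$ with zeros to $N_i$ bits.

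\subsection{Solving one level}

Put $g=2\lfloor\ell/100\rfloor$. Let $H_i$ be the repair of order $N_i$ from part 1 of Theorem~\ref{repair}, with one random description shared by all the parts. Define
\[
M_i=(G_i\ \ \ G_i'H_iI_i).
\]

\begin{thm}\label{part}
With probability $1-o(1)$, for every $i$, both $\ker M_i$ and $\ker M_i^\T$ have dimension at most $d_i=2^{1-g}N_i$.
\end{thm}
\begin{proof}
Let $M_i$ have $r$ rows and $r'$ columns. Apply the repair to $M=(G_i\ \ 0)$, $A=G_i'^\T$ and $B=(0\ \ I_i)$. The right side of~\eqref{inv} is $\min(r,r')$. So $\rank M_i\ge\min(r,r')-2^{-g}N_i$, except with probability $O(\ell^{-3})$. The bound on chunk sizes gives $|r-r'|\le\mu^{-1/4}r'\le\nu^{-1/40}DN_i\le2^{-g}N_i$. Take a union bound over the parts.
\end{proof}

Next we make what remains of these kernels visible to one small program. Let $\Phi_i$ and $\Psi_i$ each be a concatenation of $256$ independent condensers with parameters $d_i$, $t_i=2^{-g/2}N_i$ and $N_i$. Their descriptions are also shared by all the parts. Apply Theorem~\ref{cond} to each condenser, on the common kernel of the previous ones. Each divides the dimension by at least $t_i/(\ell^7d_i)\ge2^{\ell/200}$, so the final dimension is zero. With probability $1-o(1)$, for every $i$,
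\begin{equation}\label{inj}
\Phi_i\text{ is injective on }G_i'^\T(\ker M_i^\T),\qquad\Psi_i\text{ is injective on }(0\ \ I_i)(\ker M_i).
\end{equation}

The number $N_*=256\sum_it_i$ is a power of two, with $2^{\ell/2}\le N_*=O(\nu^{0.99})$. Let $H_*$ be an independent repair of order $N_*$ from part 2 of Theorem~\ref{repair}. Our programs compute, in this order,
\[
p_i=\Psi_iI_iY_i,\qquad(o_0,o_1,\ldots)=H_*(p_0,p_1,\ldots),\qquad w_i=H_iI_iY_i+\Phi_i^\T o_i,
\]
where $o_i$ has the same length as $p_i$.

The programs for $p_i$ and $w_i$ have size $O(\lambda^4N_i)$. For $i\ge1$ this is $O(\lambda^4/D)=o(1)$ times the size of $Z_{i-1}$, and we host them in the first half of $Z_{i-1}$. The programs for $p_0$, $w_0$ and $H_*$ have size $O(\lambda^4\nu^{0.99})$, and we host them in the spare array. Whenever a program reads the output of another one, it reads the stored cells. By Theorem~\ref{host}, the stored outputs satisfy
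\[
\hat p_i=\Psi_iI_iY_i+C_iZ_{i-1},\qquad\hat o=H_*\hat p+\text{const},\qquad\hat w_i=H_iI_iY_i+\Phi_i^\T\hat o_i+C_i'Z_{i-1}.
\]
Here $Z_{-1}$ is a constant, and the matrices $C_i,C_i'$ do not depend on $H_*$.

We require that $G_iZ_i+G'_i\hat w_i$ be the vector of values of part $i$, for every $i$. This is a square system of $Q\mu$ affine equations in the unknowns $(Z_i,Y_i)$.

\begin{thm}\label{level}
With probability $1-o(1)$ this system has rank at least $Q\mu-\lambda^3$.
\end{thm}
\begin{proof}
Its matrix is $\mathcal M+\mathcal A^\T H_*\mathcal B$. With respect to the parts, $\mathcal M$ is block lower triangular with diagonal blocks $M_i$, and $\mathcal B$ is block lower triangular with diagonal blocks $(0\ \ \Psi_iI_i)$. The matrix $\mathcal A$ is block diagonal with blocks $\Phi_iG_i'^\T$.

Suppose that a nonzero vector lies in $\ker\mathcal M\cap\ker\mathcal B$, and let $(Z_i,Y_i)$ be its first nonzero block. This block is in $\ker M_i$ and has $\Psi_iI_iY_i=0$. By~\eqref{inj}, $Y_i=0$. Then $G_iZ_i=0$, so $Z_i=0$, a contradiction.

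Suppose that a nonzero vector lies in $\ker\mathcal M^\T\cap\ker\mathcal A$, and let $u_i$ be its last nonzero block. Then $M_i^\T u_i=0$ and $\Phi_iG_i'^\T u_i=0$. By~\eqref{inj}, $G_i'^\T u_i=0$. Also $G_i^\T u_i=0$, which contradicts the independence of the rows of $(G_i\ \ G_i')$.

So for $(\mathcal M,\mathcal A,\mathcal B)$ the right side of~\eqref{inv} is $Q\mu$. The deficiency is at most $N_*$, and $H_*$ reduces it to at most $\lambda^3$.
\end{proof}

We repeat the random choices of the level until this rank is reached. We keep a maximal independent set of equations and solve it by Gaussian elimination. The keys of the other equations, at most $\lambda^3$ in number, become exceptions. All of this takes expected polynomial time.

The second half of $Z_i$ in the last uncut part has $\Omega(\nu)$ bits. It hosts no program and is the input of none. It is therefore large enough to supply the spare array of the next level, whose parameter is at most $\nu^{1/0.999}$.

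\subsection{Space and query time}

The arrays $Z$ and $Y$ take at most $n$ bits over all levels, and hosting adds nothing. Each level also stores $O(\ell\lambda^{17})$ bits of seeds and descriptions, $O(1)$ pointers, parameters and polynomials of $O(\log n)$ bits each, and its exceptions. The values of $\ell$ decrease geometrically. So the redundancy is $O(\log n\,(\log\log n)^{17})$.

We keep the exceptions and the boundaries between levels in fusion trees~\cite{FW} over $\Theta(\log n)$-bit words. These store $\log^{O(1)}n$ keys in linear space and support predecessor search in constant time. The most significant bit of a word can also be found in constant time~\cite{FW}. This tells us the part to which a chunk, a cell of $Z$, or a cell of $p$ belongs. Positions inside a part are computed from $N_i$ and the shared directory.

A query first checks the exceptions and finds its level. It evaluates the hash functions, reads the two cells of equation~\eqref{row}, and returns the parity of $(u\wedge z_i)\oplus(u'\wedge z_{i'})$. Table entries and window cells are stored outputs, so they are read directly. A main cell is read directly or, if it is used as a host, is recovered by Theorem~\ref{host}. The recovery reads only descriptions, seeds, the array $Y$, and stored cells of programs. None of these needs recovery in turn, so the query takes constant time. This completes the proof of Theorem~\ref{main}.

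\section{Membership Queries}\label{s:member}

As in~\cite{porat,DP}, we store a fingerprint as the value of each key, and accept a query if the dictionary returns its fingerprint. The answer for a non-key is computed from the fingerprints of many keys, so pairwise independence of the fingerprints does not suffice for the analysis. We use small bias instead.

\begin{thm}
Let $U=n^{O(1)}$ and $k\le n$. There is a structure of $nk+k\,\Ot(\log n)$ bits, with query time $O(k)$, that accepts all $n$ given keys. It accepts any fixed other element with probability at most $2^{-k}(1+O(k/n))$, over the random choices of the preprocessing.
\end{thm}
\begin{proof}
We use $k$ independent copies, so it suffices to reach probability $1/2+O(1/n)$ for $k=1$. Let $x$ be a non-key, and let $\nu_0>\nu_1>\cdots$ be the parameters of the levels.

Before sorting, apply a random affine permutation modulo a prime $p\ge U$. Repeat until, for every $j$, at least $\nu_j$ keys lie below $10\nu_jp/n$. By Chebyshev's inequality an attempt succeeds with probability at least $1/2$. Hence $x$ is sent to level $j$ with probability $O(\nu_j/n)$. We accept the exceptions, and reject all other queries that fall below the smallest level.

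In each level, we choose the fingerprints after the system and the exceptions have been fixed. A universal hash function maps $y$ to $(y_1,\ldots,y_5)\in[L]^5$, where $L=\lceil\nu^{0.8}\rceil$. We host five new independent tables of Theorem~\ref{table} in unused cells of the spare array. The fingerprint $f(y)$ is the parity of $T_1[y_1]\wedge\cdots\wedge T_5[y_5]$.

We solve the system by a fixed affine function of the values. Then $x$ is accepted exactly when $f(x)+\sum_{y\in I}f(y)$ equals a certain constant, for a certain set $I$ of keys of the level. Neither the constant nor $I$ depends on $f$. Except with probability $O(\nu^{-3})$, no key of the level has the same $5$-tuple as $x$. The expression is then a sum, over the $\omega$ bit positions, of one nonzero $5$-linear form.

Such a form has bias at most $15/16$ on uniform inputs, because the coefficient of some variable of the last table is nonzero with probability at least $2^{-4}$. So for uniform tables the sum has bias at most $(15/16)^\omega\le\nu^{-2}$. The sum is linear in each table, so replacing the uniform tables by ours, one at a time, changes the bias by at most $5\varepsilon$. Altogether $x$ is accepted with probability at most $1/2+\sum_jO(\nu_j/n)\,\nu_j^{-2}=1/2+O(1/n)$.
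\end{proof}

\section{Conclusions and Open Problems}

A retrieval dictionary can carry its own hash functions, answer queries in optimal time, and still have redundancy $\Ot(\log n)$. This is within a factor $(\log\log n)^{O(1)}$ of the nonconstructive bound.

The statement one would like is redundancy $O(\log n+\log\log U)$ with the same query time and linear preprocessing. We fall short of it in two ways. First, the recursion of Theorem~\ref{repair} has $\Theta(\log\log n)$ levels, and each of them spends fresh random bits. So tuning our parameters will not reach $O(\log n)$. Reaching it, even with polynomial query time, would give explicit universal sets of size $2^nn^{O(1)}\log U$. Second, we solve our system by general Gaussian elimination, and we do not know how to reach polylogarithmic redundancy with near-linear preprocessing. It would also be interesting to remove the parity instruction while keeping constant query time for $k=1$.

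\end{document}
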